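# VERTEX OPERATORS OF AFFINE QUANTUM ALGEBRAS: THE GROUND STATES.

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Kirillov–Reshetikhin module with a perfect crystal, over an untwisted or twisted affine quantum algebra, defines an integrable antiferromagnetic spin chain. We prove, for all $0<q<1$, that its vertex operators are unitary and that the trace formula of the Kyoto school defines pure ground states with a spectral gap. The ground state energy is computed from the Drinfeld realization, by one formula valid in all types. The Bethe ansatz values for the Sutherland and Takhtajan–Babujian chains follow as $q\to1$.

## §0. INTRODUCTION.

Let $\mathcal U_q$ be the quantum algebra of an affine Dynkin diagram $X_{\tilde n}^{(k)}$. Let $W$ be a Kirillov–Reshetikhin module attached to a vertex $r$, with a perfect crystal of level $\ell$ (hypothesis (P) of §2) and highest weight $\mu$, equal to $s$ times the fundamental weight. For $0<q<1$ the R-matrix of $W$ gives a Hermitian operator $h=-R'(1)$ on $W\otimes W$, hence a spin chain
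$$\mathbf H=\sum_{j\in\mathbb Z}h_{j,j+1}.$$
The simplest case is the massive XXZ antiferromagnet.

The aim of this paper is to prove that the vacuum of this chain is described by the highest weight modules of $\mathcal U_q$, and to read its energy off the Drinfeld relations.

Let $V(\Lambda)$ be an integrable highest weight module of level $\ell$, $\mathcal H_\Lambda$ its Hilbert completion and $D$ its degree operator. There is a permutation $\sigma$ of the dominant weights of level $\ell$ with a vertex operator $\Phi$ from $V(\Lambda)$ to a completion of $V(\sigma\Lambda)\otimes W$. Denote by $\Phi^{(N)}$ its $N$-th iterate.

**Theorem.** *Assume* (P) *and let* $q=e^{-\eta}$, $\eta>0$.

A) *Up to a scalar, $\Phi$ is a unitary operator $\mathcal H_\Lambda\to\mathcal H_{\sigma\Lambda}\otimes W$. Its iterates transform $D$ into the corner transfer matrix Hamiltonian (proposition §7.2).*

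B) *The ground state energy per site of $\mathbf H$ is*
$$\mathsf e=-(\lambda_r|\mu)-2\tilde d_r\sum_{n\ge1}\frac{q_r^{sn}[sn]_{q_r}}{n}\,\big(b_{\tilde d_rn}^{-1}\big)_{rr},\tag{0.1}$$
*where $b_m=(b_{ijm})$ is the matrix of structure constants of the Drinfeld realization, recalled in §1.*

C) *For $X$ acting on the sites $-N+1,\dots,0$ put*
$$\omega_\Lambda(X)=\frac{\operatorname{tr}_{V(\Lambda)}\big(q^{-2\rho}\,\Phi^{(N)*}X\,\Phi^{(N)}\big)}{\operatorname{tr}_{V(\Lambda)}q^{-2\rho}}.$$
*This extends to a periodic state of the infinite chain, and for every local observable $X$*
$$\omega_\Lambda\big(X^*[\mathbf H,X]\big)\ge\gamma\,\big(\omega_\Lambda(X^*X)-|\omega_\Lambda(X)|^2\big),\qquad\gamma=\frac{\pi^2}{\eta\cosh^2(\pi^2/\eta)}.$$
*In particular $\omega_\Lambda$ is a pure ground state with spectral gap at least $\gamma$.*

Hypothesis (P) is known for all vertices and all levels in the nonexceptional types [28], [34], [18]. It is also known for several exceptional families, such as those of [23] and [31] (for the polarizations see [28], [33]). It is expected to hold always [20].

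We do not prove that the $\omega_\Lambda$ are the only periodic ground states, and $\gamma$ is not the optimal constant.

The Drinfeld realization [15] was established by Beck [5] in the untwisted case, and by Damiani [10], [11] in the twisted case. It is the main tool for computing with vertex operators. Here we use the uniform presentation of [10]: its matrices $b_m$ and its translations $t_i$ determine one component of $\Phi$ completely. This gives (0.1) and the purity of the states.

The picture that we justify originates in Baxter's corner transfer matrices [4], [38]. It was proved for crystals, that is at $q=0$, in [27]. Foda and Miwa [17] proposed it for $q\ne0$, and it was developed in [13], [24], [26] into a method for computing correlation functions. In those works the identification of vertex operators with lattice objects is a working hypothesis, checked to low order in $q$. Date, Jimbo and Okado [12] proved that vertex operators preserve crystal lattices, which is a $q$-adic statement. Etingof [16] studied their iterates in type $A_1^{(1)}$.

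For the XXZ chain of spin $1/2$ much is known by other means: the energy [40], the correlation functions [29], [30], and Néel order [1]. For higher spin [37], [3] and higher rank [36], [35], the energy was obtained from the Bethe ansatz. Those derivations assume which Bethe vector is the ground state and where its roots lie. To our knowledge B) and C) had not been proved in these cases. No Bethe vector is used below.

In sections §1 and §2 we recall the two presentations of $\mathcal U_q$, the modules and the R-matrices.

In section §3 we count vertex operators.

In section §4 we show that their two-point functions have poles only at powers of $q$, up to roots of unity. This turns an estimate at $q=0$ into convergence on the whole interval $0<q<1$.

In section §5 we prove unitarity. The exchange and inversion relations of [13], [26] become identities between bounded operators.

Section §6 computes the extremal component of $\Phi$. Exponential formulas of this kind appear in [14].

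Section §7 proves A) and B). The lower bound for the energy comes from the inequality $D\ge0$.

Section §8 proves C). The transfer operator is an inner function on an annulus, and the gap comes from the integrality of its winding number. The positivity is a discrete analogue of that for half-sided modular inclusions [39].

Section §9 treats the isotropic limit, and the notations are collected in §10.

## §1. PRELIMINARIES: the TWO PRESENTATIONS.

**Notation 1.** We follow [10]. The set of vertices is $I=I_0\cup\{0\}$, and $\alpha_0$ has coefficient $1$ in $\delta$. We have $(\alpha_i|\alpha_j)=d_ia_{ij}$ with $\min d_i=1$, $q_i=q^{d_i}$ and $(\rho|\alpha_i)=d_i$.

For $i\in I_0$ put $\tilde d_i=1$ if $k=1$ or the type is $A_{2n}^{(2)}$, and $\tilde d_i=d_i$ otherwise. The *classical part* of a weight is its projection on the span of the $\alpha_i$ ($i\in I_0$). In this span define $\lambda_i$ by $(\lambda_i|\alpha_j)=\tilde d_i\delta_{ij}$.

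The algebra $\mathcal U_q$ is generated over $\mathbb K=\mathbb Q(q)$ by $E_i,F_i,K_i^{\pm1}$ ($i\in I$). Roots of unity are adjoined when needed. The antipode is $S$, and
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Kashiwara's conventions on crystals apply to the generators $e_i=q_iK_i^{-1}E_i$ and $f_i=q_iK_iF_i$. The formulas $E_i^*=f_i$, $F_i^*=e_i$, $K_i^*=K_i$ define an anti-involution compatible with $\Delta$. A form is *contravariant* if $y^*$ is adjoint to $y$ for all $y$.

**Remark 2.** (See [10], [11].) The algebra $\mathcal U_q$ is generated by $C^{\pm1}=K_\delta^{\pm1}$, $K_i^{\pm1}$, $X^\pm_{i,m}$ and $H_{i,m}$, where $i\in I_0$, $\tilde d_i\mid m$, and $m\ne0$ for $H_{i,m}$. These have weights $\pm\alpha_i+m\delta$ and $m\delta$, and are set to zero if $\tilde d_i\nmid m$. We have $X^+_{i,0}=E_i$ and $X^-_{i,0}=F_i$. We use the following facts.

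i) The relations include
$$[H_{i,m},X^\pm_{j,l}]=\pm b_{ijm}C^{\frac{m\mp|m|}2}X^\pm_{j,l+m},\qquad[H_{i,m},H_{j,l}]=\delta_{m+l,0}\,b_{ijm}\frac{C^m-C^{-m}}{q_j-q_j^{-1}}.$$
Here $b_{ijm}=[\tilde ma_{ij}]_{q_i}/\tilde m$ if $\tilde m=m/\max\{\tilde d_i,\tilde d_j\}$ is an integer, and $b_{ijm}=0$ if it is not. The exception is the short vertex $1$ of $A_{2n}^{(2)}$, where $b_{11m}=[2m]_q(q^{2m}+(-1)^{m-1}+q^{-2m})/m$.

ii) The matrix $b_m=b_{-m}=(b_{ijm})_{\tilde d_i,\tilde d_j\mid m}$ is invertible whenever $q$ is not a root of unity [8], [9]. Its diagonal dominates for large $m$. Hence $(b_m^{-1})_{ii}=O(mq^{2m})$, locally uniformly in $q\in(0,1)$.

iii) There is an automorphism $t_i$ with $X^\pm_{i,m}\mapsto X^\pm_{i,m\mp\tilde d_i}$ and $K_i\mapsto K_iC^{-\tilde d_i}$, which fixes the other generators.

iv) The $X^\pm_{i,m}$ act locally nilpotently on integrable modules, and $X^-_{i,\tilde d_i}\in C^{-\tilde d_i}K_i\,\mathcal U_q^+$. Here $\mathcal U_q^+$ and $\mathcal U_q^-$ are generated by the $E_j$ and by the $F_j$ ($j\in I$).

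v) Modulo terms whose second factor has positive nonzero classical weight, we have for $m>0$ (see [8], [9])
$$\Delta(H_{i,m})\equiv H_{i,m}\otimes1+C^m\otimes H_{i,m},\qquad\Delta(H_{i,-m})\equiv H_{i,-m}\otimes C^{-m}+1\otimes H_{i,-m}.$$

**Remark 3.** Let $\mathcal R=\sum y'\otimes y\in\mathcal U_q^-\hat\otimes\,\mathcal U_q^+$ be the inverse of the quasi-R-matrix of [32, Ch. 4]. It satisfies $\mathcal R\Delta(E_i)=(E_i\otimes1+K_i^{-1}\otimes E_i)\mathcal R$. Therefore $\Upsilon=\sum y'S(y)$ satisfies $E_i\Upsilon=K_i^{-2}\Upsilon E_i$. In a simple module of highest weight $\Lambda$, it follows that $\Upsilon$ acts on the weight $\nu$ by $q^{|\nu+\rho|^2-|\Lambda+\rho|^2}$.

## §2. PRELIMINARIES: MODULES and R-MATRICES.

**Notation 1.** Let $P_\ell$ be the finite set of dominant integral weights of level $\ell\ge1$, modulo $\delta$. The number $c=(\Lambda|\delta)$ is the same for all $\Lambda\in P_\ell$. We write $\Lambda(i)$ for the value of $\Lambda$ on the $i$-th simple coroot.

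The module $V(\Lambda)$ has highest weight vector $u=u_\Lambda$ and a contravariant form with $(u,u)=1$. Define $D\ge0$ by $Du=0$ and $[D,F_i]=\delta_{i0}F_i$. Let $\pi_n$ be the projection on its eigenspace $V(\Lambda)_n$, and put $\hat V(\Lambda)=\prod_nV(\Lambda)_n$.

For a finite dimensional module $M$, the dual is $M^*$. The module $M_z$ is $M$ with $E_0,F_0$ replaced by $zE_0,z^{-1}F_0$.

**Definition 2.** Fix $r\in I_0$ and put
$$\mu=c\lambda_r,\qquad d=\tilde d_r,\qquad p=q_r,\qquad s=cd/d_r,$$
so that $p^s=q^{cd}$. The Kirillov–Reshetikhin module $W$ is the simple module generated by a vector $v$ of weight $\mu$ such that
$$X^+_{i,m}v=0,\qquad H_{i,m}v=0\ \ (i\ne r),\qquad H_{r,dn}v=\frac{[sn]_p}{n}\,\mathsf a^nv.$$
Then $F_iv=0$ for $i\in I_0\setminus\{r\}$, and $X^-_{r,d}v=\mathsf ap^sF_rv$. We normalize $\mathsf a$ as in the fusion construction [28], [34]. Thus $W$ lies in a tensor product of fundamental modules with parameters in $\pm q^{\mathbb Z}$, and it has a contravariant form with $(v,v)=1$.

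**Hypothesis (P).** Let $\mathcal O\subset\mathbb K$ be the local ring at $q=0$. The form on $W$ is positive definite for small $q>0$, and $L=\{x\mid(x,x)\in\mathcal O\}$ carries a crystal pseudobase (a crystal base up to signs). Its crystal $B$ is perfect of level $\ell$.

From perfectness we use three properties. The crystal $B\otimes B$ is connected. Every $\varepsilon(b)$ has level at least $\ell$. Finally, $\varepsilon$ and $\varphi$ are bijections from the elements of level $\ell$ onto $P_\ell$. We define $\sigma$ by $\sigma(\varphi(b))=\varepsilon(b)$ for these elements.

**Remark 3.** Let $W^\vee$ be $W$ with $e_i,f_i,K_i$ acting as $-f_i,-e_i,K_i^{-1}$. It satisfies (P) with the dual crystal, and all that we prove in §§2–5 applies to it as well. The form identifies $W^*$ with $W^\vee$, except that $e_i,f_i$ are multiplied by $q_i^{-1},q_i$. So $W^*\cong W^\vee_z$ with $z=q^{-(\rho|\delta)}$.

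**Remark 4.** Let $\mathcal A\subset\mathbb K$ be the principal ideal domain of functions with no pole in $(0,1)$. The vectors $u$ and $v$ generate $\mathcal A$-lattices in $V(\Lambda)$ and $W$, and their specializations at any $q\in(0,1)$ are simple.

For $V(\Lambda)$ this is the Casimir argument of [32, Ch. 6], which applies because the Drinfeld pairing stays nondegenerate [8], [9]. For $W$ it holds because the character of a Kirillov–Reshetikhin module is the same for all $q$ that are not roots of unity [21], [22].

So the forms never degenerate on $(0,1)$, and by continuity they are positive definite there. The Gram–Schmidt process gives orthonormal weight bases continuous in $q$, by which we identify the spaces for different $q$. Let $\mathcal H_\Lambda$ be the complex Hilbert completion of $V(\Lambda)$.

**Notation 5.** A *monomial* is an element $\zeta q^m$, with $\zeta$ a root of unity and $m\in\mathbb Z$. Let $\mathcal G$ be the group of power series
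$$\prod_{\zeta,m}(1-\zeta q^mt)^{n_{\zeta,m}}$$
in which finitely many $\zeta$ occur, and each $\sum_mn_{\zeta,m}q^m$ is the expansion at $0$ of an element of $\mathbb Z[q^{\pm1},(1-q^N)^{-1}\ (N\ge1)]$.

Let $\mathcal G_+$ be the subgroup where $n_{\zeta,m}=0$ for $m\le0$. An element of $\mathcal G_+$ converges for $|t|<q^{-1}$, locally uniformly in $q\in(0,1)$. Its $n$-th coefficient vanishes to order at least $n$ at $q=0$.

**Remark 6.** Let $M,N\in\{W,W^*\}$. We use two known facts.

i) The module $M\otimes N_t$ is simple unless $t$ is a monomial [7], [22].

ii) On $M\otimes N_t$ the element $\mathcal R$ acts as $\varrho(t)R_0(t)$ with $\varrho\in\mathcal G$. The matrix $R_0(t)$ is rational, and it is regular and invertible at $t=0$ and wherever $M\otimes N_t$ is simple. See [19], and [2, Appendix A] for the scalar factor of fundamental modules; this factor is multiplicative under fusion.

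**Lemma 7.** *Let $R(z):W_z\otimes W\to W\otimes W_z$ be the homomorphism fixing $v\otimes v$. For $q\in(0,1)$ it is regular and unitary on $|z|=1$, it is continuous in $q$, and $R(1)=1$. In particular $h=-R'(1)$ is Hermitian.*

*Proof:* Work first over $\mathbb K$. If $z$ is a root of unity, then $v\otimes v$ generates $W_z\otimes W$, because $B\otimes B$ is connected. So $R$ has no pole there, and $R(1)=1$. Its nonzero poles are therefore monomials with $m\ne0$.

For transcendental $q$ and $|z|=1$, the operator $R(z)^*R(z)$ is an endomorphism fixing $v\otimes v$. It equals $1$ by remark 6,i) and continuity. Unitarity bounds the coefficients of the numerator of $R$, so these have no pole in $(0,1)$. ∎

## §3. VERTEX OPERATORS: EXISTENCE and UNIQUENESS.

**Definition 1.** A *vertex operator* is a homomorphism $\Phi:V(\Lambda)\to\hat V(\Lambda')\otimes M$, with $M$ finite dimensional. We put $\Phi(z)=(z^D\otimes1)\Phi z^{-D}$. This is a vertex operator for $M_z$.

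**Remark 2.** Since $\Phi u$ is killed by the $E_i$,
$$(S(y)\otimes1)\Phi u=(1\otimes y)\Phi u\qquad(y\in\mathcal U_q^+).\tag{3.1}$$
So $\Phi$ is determined by the coefficient $w\in M$ of $u_{\Lambda'}$ in $\Phi u_\Lambda$. This identifies the space of vertex operators with the part of weight $\Lambda-\Lambda'$ of
$$M^{\Lambda'}=\{w\in M\mid e_i^{\Lambda'(i)+1}w=0\ \ \forall i\in I\}$$
(see [12], [19]).

**Lemma 3.** *Let $\Lambda\in P_\ell$ and $\Lambda'=\sigma\Lambda$.*

i) *For $M,N\in\{W,W^*\}$, the space $(M\otimes N_t)^{\Lambda'}$ has dimension at most $1$ over $\mathbb K(t)$.*

ii) *The space $W^{\Lambda'}$ has dimension $1$ and weight $\Lambda-\Lambda'$.*

*Proof:* In a module with a crystal pseudobase, the reduction modulo $q$ of $\ker e_i^{n+1}$ is spanned by the $b$ with $\varepsilon_i(b)\le n$. Hence $\dim M^{\Lambda'}\le\#\{b\mid\varepsilon(b)\le\Lambda'\}$. By perfectness this number is $1$ for $W$, for $W^\vee$ and for their tensor products. Remark §2.3 and specialization at $t=1$ give i).

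For ii), put $W_i=f_i^{\Lambda'(i)+1}W$ and $B_i=\{b\mid\varepsilon_i(b)>\Lambda'(i)\}$. Then $B_i$ is a basis of the reduction of $W_i$, and $W^{\Lambda'}$ is the orthogonal complement of $\sum W_i$. It suffices to show that $\dim\sum W_i=\#\bigcup B_i$ in the weight $\Lambda-\Lambda'$.

Suppose $\#I\ge3$. Any two vertices $i\ne j$ span a diagram of finite type. The codimension of $W_i+W_j$ is the number of simple summands in the tensor product of $W$ with the module of highest weight $\Lambda'$ of this rank two subalgebra. By the tensor product rule it equals $\#B-\#(B_i\cup B_j)$. So $B_i\cap B_j$ is a basis of the reduction of $W_i\cap W_j$. The complex
$$\bigoplus_{i<j}W_i\cap W_j\longrightarrow\bigoplus_iW_i\longrightarrow W$$
therefore reduces to a complex that is exact in the middle. Ranks can only drop under reduction, and the sum of the two ranks is at most $\sum\dim W_i$. Hence neither rank drops, which is the claim.

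In types $A_1^{(1)}$ and $A_2^{(2)}$ all the elements of $B$ of weight $\Lambda-\Lambda'$ have level $\ell$ (see the explicit crystals in [28]). So $B_0\cap B_1$ is empty in this weight, and the sum $W_0+W_1$ is direct there. ∎

**Notation 4.** From now on $\Phi=\Phi_\Lambda:V(\Lambda)\to\hat V(\sigma\Lambda)\otimes W$ is the vertex operator attached to a primitive vector of the $\mathcal A$-lattice in $W^{\sigma\Lambda}$. By (3.1) and remark §2.4 its matrix coefficients lie in $\mathcal A$, and it is nonzero at every $q\in(0,1)$. Its transpose $\Phi^*:V(\sigma\Lambda)\otimes W\to\hat V(\Lambda)$ is also a homomorphism, and amounts to a vertex operator for $W^*$.

## §4. TWO-POINT FUNCTIONS.

**Lemma 1.** *Let $M,N\in\{W,W^*\}$, and let*
$$\Phi^N:V(\Lambda)\to\hat V(\Lambda')\otimes N,\qquad\Phi^M:V(\Lambda')\to\hat V(\Lambda'')\otimes M$$
*be nonzero vertex operators of level $\ell$. Let $G(t)\in(M\otimes N)[[t]]$ be the coefficient of $u_{\Lambda''}$ in $(\Phi^M\otimes1)\Phi^N(t)u_\Lambda$. Then $G$ is an element of $\mathcal G$ times a polynomial.*

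*Proof:* We derive the $q$-difference equation of [19]. The coefficient of $u_{\Lambda''}$ in $\Phi^Mx$ is a $\mathcal U_q^-$-linear function of $x$. Together with (3.1), this shows that applying $\mathcal R$ to $G(t)$ amounts to inserting $\Upsilon$ between the two operators. By remark §1.3,
$$\varrho(t)R_0(t)G(t)=\Xi\,G(q^{-m}t),\qquad m=2(\Lambda'+\rho|\delta),$$
where $\Xi$ is invertible and does not depend on $t$.

The vector $G(t)$ lies in $(M\otimes N_t)^{\Lambda''}$, and $G(0)\ne0$. By lemma §3.3,i) we can write $G=f\,\mathbf w$, where $f$ is a scalar series with $f(0)=1$ and $\mathbf w$ is a polynomial vector with coprime coordinates.

Then $f(q^{-m}t)/\big(f(t)\varrho(t)\big)$ is rational. Its zeros and poles can occur only at poles of $R_0^{\pm1}$, which are monomials. Hence $f(q^{-m}t)/f(t)\in\mathcal G$. Dividing the exponent series of notation §2.5 by $q^{-m}-1$ gives $f\in\mathcal G$. ∎

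**Lemma 2.** *Let $F\in\mathcal A[[t]]$ be an element of $\mathcal G$ times a polynomial. Suppose that its coefficients tend to $0$, either $q$-adically or at one transcendental $q\in(0,1)$. Then $F$ converges for $|t|<q^{-1}$, locally uniformly in $q\in(0,1)$.*

*Proof:* Write $F=f_+Q$, with $f_+\in\mathcal G_+$ and $Q$ rational with poles among the $\zeta q^m$, $m\ge0$. The coefficients of $f_+^{-1}$ decay exponentially in both senses, so those of $Q$ tend to $0$. Thus $Q$ has no pole in the closed unit disc, and it is a polynomial. Its coefficients have no pole in $(0,1)$, since the same is true of $F$ and $f_+^{-1}$. ∎

The next lemma is the estimate underlying [12].

**Lemma 3.** *The $q$-adic order of $\pi_n\Phi u$, with respect to the crystal lattices, tends to infinity with $n$.*

*Proof:* Write $\Phi u=\sum\phi_n$, where the first factor of $\phi_n$ has weights $\sigma\Lambda-\beta$ with $\beta$ of height $n$. Let $o_n$ be the order of $\phi_n$, and let $n_0$ bound the lengths of the strings of $W$. It is enough to prove
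$$o_n>\min\{o_{n-1},\dots,o_{n-n_0}\}\qquad(n>0).$$

Fix $i$, and choose bases of the two lattices made of $i$-strings. In the tensor product of two strings, a weight vector killed by $e_i$ has the form
$$\sum_{j=0}^lc_j\,f_i^{(j)}x\otimes f_i^{(l-j)}y,\qquad c_j\in qc_0\mathcal O\ \text{ for }j\ge1.$$
If the inequality failed, the reduction of $q^{-o_n}\phi_n$ would involve only terms with $j=0$. It would then be killed by $\tilde e_i\otimes1$ for every $i$. This is impossible for $n>0$. ∎

**Definition 4.** A vector $x$ of $\hat V(\Lambda)\otimes M$ is *rapid* if $\|\pi_nx\|=O(\theta^n)$ for all $\theta>q^{1/2}$.

The $i$-strings meeting $V(\Lambda)_n$ have length $O(\sqrt n)$. So the generators of $\mathcal U_q$ have norm $e^{O(\sqrt n)}$ on $V(\Lambda)_n$. Hence the rapid vectors form a submodule, on which the scalar product is contravariant.

**Proposition 5.** *Let $q\in(0,1)$. Then $\Phi$ is a nonzero multiple of an isometry $\mathcal H_\Lambda\to\mathcal H_{\sigma\Lambda}\otimes W$. The images of $V(\Lambda)$ under $\Phi$, and of $V(\sigma\Lambda)\otimes W$ under $\Phi^*$, consist of rapid vectors. The numbers $\|\Phi u\|$ and $\|\Phi^*(u\otimes w)\|$ ($w\in W$) are continuous in $q$.*

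*Proof:* The series $\sum_n\|\pi_n\Phi u\|^2t^n$ is a coefficient of a two-point function with $M=W^*$, $N=W$. By lemmas 1–3, $\Phi u$ is rapid and its norm is continuous in $q$. Hence $\Phi x$ is rapid for all $x\in V(\Lambda)$. The form $(\Phi x,\Phi y)$ is contravariant, so it equals $\|\Phi u\|^2(x,y)$.

Similarly $\sum_n\|\pi_n\Phi^*(u\otimes w)\|^2t^n$ is a coefficient of a two-point function with $M=W$, $N=W^*$. It converges at $t=1$ because $\Phi^*$ is bounded, so lemma 2 applies. Finally, $u\otimes W$ generates $V(\sigma\Lambda)\otimes W$. ∎

For real $q$ we now normalize $\Phi$ to be an isometry. Its matrix coefficients are continuous in $q$, so $\Phi$ is strongly continuous in $q$.

## §5. UNITARITY and the EXCHANGE RELATION.

**Remark 1.** Call a bounded operator $T:\mathcal H_\Lambda\otimes M\to\mathcal H_{\Lambda'}\otimes N$ an *intertwiner* if it restricts to a homomorphism $V(\Lambda)\otimes M\to\hat V(\Lambda')\otimes N$. Here $M$ and $N$ are finite dimensional, with positive contravariant forms.

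For each $i$, the space $V(\Lambda)\otimes M$ is an orthogonal sum of finite dimensional modules over $\langle E_i,F_i,K_i^{\pm1}\rangle$. The condition on $T$ says that all its blocks between such summands are homomorphisms. It follows that products and adjoints of intertwiners are intertwiners, and so are their tensor products with the identity of a further factor.

**Notation 2.** For $|z_j|=1$ put
$$\Phi^{(N)}(z_1,\dots,z_N)=(\Phi(z_1)\otimes1)\cdots\Phi(z_N):\ \mathcal H_\Lambda\to\mathcal H_{\sigma^N\Lambda}\otimes W_{z_1}\otimes\dots\otimes W_{z_N}.$$
We write $\Phi^{(N)}$ when all $z_j=1$.

**Theorem 3.** *For $q\in(0,1)$ the operator $\Phi$ is unitary. There is a function $\kappa_\Lambda(z)$ of modulus $1$, continuous in $q$ and in $z$ for $|z|=1$, such that on $\mathcal H_\Lambda$*
$$R(z_1/z_2)\,\Phi^{(2)}(z_1,z_2)=\kappa_\Lambda(z_1/z_2)\,\Phi^{(2)}(z_2,z_1).\tag{5.1}$$

*Proof:* Suppose first that $q$ is transcendental. For $|z|=1$ consider the two intertwiners
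$$\Phi(z)\Phi^*\qquad\text{and}\qquad(\Phi^*\otimes1)(1\otimes R(z))(\Phi(z)\otimes1)$$
from $\mathcal H_{\sigma\Lambda}\otimes W$ to $\mathcal H_{\sigma\Lambda}\otimes W_z$. Each gives a vertex operator for $W_z\otimes W^*$. By lemma §3.3,i) they are proportional for all but finitely many $z$.

As $z\to1$ they tend strongly to $\Phi\Phi^*$ and to $1$. So the nonzero projection $\Phi\Phi^*$ is a scalar, and it equals $1$.

The same lemma shows that $R(z)\Phi^{(2)}(z,1)$ and $\Phi^{(2)}(1,z)$ are proportional for almost all $z$, hence for all $z$. Conjugating by $z_2^D$ gives (5.1).

For arbitrary $q\in(0,1)$, relation (5.1) follows by strong continuity. By proposition §4.5, the equality $\|\Phi^*(u\otimes w)\|=\|w\|$ also passes to the limit. So the intertwiner $1-\Phi\Phi^*$ kills the generating subspace $u\otimes W$, and it vanishes. ∎

## §6. The EXTREMAL COMPONENT in the DRINFELD REALIZATION.

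We work over $\mathbb K$, with $\Phi$ as in notation §3.4, until proposition 4.

**Notation 1.** Define $\Psi=\Psi_\Lambda:V(\sigma\Lambda)\to\hat V(\Lambda)$ by $\Psi x=\Phi^*(x\otimes v)$. Put $X_l=X^-_{r,dl}$. For $n\ne0$ put
$$J_n=\sum_j(b_{dn}^{-1})_{rj}H_{j,dn},\qquad\beta_n=(b_{dn}^{-1})_{rr}.$$
On modules of level $\ell$ we have $C^d=p^s$. So by remark §1.2,i), for $n>0$,
$$[J_n,X_l]=-p^{sn}X_{l+n},\qquad[J_{-n},X_l]=-X_{l-n},$$
$$[J_{\pm n},H_{r,\mp dn}]=\pm[sn]_p,\qquad[J_n,J_{-n}]=\beta_n[sn]_p.$$
Moreover the $J_n$ commute with $X^\pm_{i,m}$ and $H_{i,m}$ for $i\ne r$. Define
$$\Gamma_-=\exp\sum_{n>0}\frac{(\mathsf ap^s)^n}{n}J_{-n},\qquad\Gamma_+=\exp\Big(-\sum_{n>0}\frac{\mathsf a^{-n}}{n}J_n\Big),\qquad Z=\Gamma_-^{-1}\Psi\Gamma_+^{-1}.$$

**Lemma 2.** *The operator $Z$ commutes with all the $H_{i,m}$, and with $F_i$ for $i\in I_0\setminus\{r\}$. Moreover $X_1Z=-\mathsf aZX_0$.*

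*Proof:* By remark §1.2,v), $\Psi$ commutes with $H_{i,m}$ for $i\ne r$, and for $n>0$
$$[H_{r,dn},\Psi]=\frac{[sn]_p}{n}(\mathsf ap^s)^n\Psi,\qquad[H_{r,-dn},\Psi]=\frac{[sn]_p}{n}\mathsf a^{-n}\Psi.$$
These are exactly the commutators produced by $\Gamma_-$ and $\Gamma_+$. For $i\in I_0\setminus\{r\}$ we have $F_iv=0$ and $K_iv=v$, so $F_i$ commutes with $\Psi$, and hence with $Z$.

Next, $X_1$ is a multiple of $C^{-d}[H_{r,d},F_r]$. By remark §1.2,v), the terms of $\Delta(X_1)$ that may act nontrivially on $x\otimes v$ are $1\otimes X_1$ and those whose second factor has a weight $m\delta$. By remark §1.2,iv) we have $0\le m<d$, and the term with $m=0$ is $X_1\otimes C^{-d}K_r$. The terms with $0<m<d$ kill $v$, because $H_{j,m'}v=0$ unless $d\mid m'$.

Putting $\Psi_1x=\Phi^*(x\otimes F_rv)$, we obtain
$$X_0\Psi=p^{-s}\Psi X_0+\Psi_1,\qquad X_1\Psi=p^s\Psi X_1+\mathsf ap^s\Psi_1.$$
Eliminating $\Psi_1$ gives
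$$(X_1-\mathsf ap^sX_0)\Psi=-\mathsf a\,\Psi\,(X_0-\mathsf a^{-1}p^sX_1).$$
By notation 1, $(X_1-\mathsf ap^sX_0)\Gamma_-=\Gamma_-X_1$ and $\Gamma_+(X_0-\mathsf a^{-1}p^sX_1)=X_0\Gamma_+$. The last claim follows. ∎

**Lemma 3.** *There is $n_\Lambda\in\mathbb Q$ such that $Z$ maps the subspace of classical weight $\nu$ and degree $n$ bijectively onto that of classical weight $\nu+\mu$ and degree $n+(\lambda_r|\nu)+n_\Lambda$. It sends extremal weight vectors to extremal weight vectors.*

*Proof:* Decompose $Z$ as a sum of operators $Z'$, each having this form for a different value of the constant $n_\Lambda$. Each $Z'$ satisfies the relations of lemma 2.

Let $\vartheta$ be $t_r$ composed with the rescaling $X^\pm_{r,m}\mapsto(-\mathsf a)^{\pm1}X^\pm_{r,m}$. Since $p^s=q^{cd}$, we have $\vartheta(y)Z'=Z'y$ for $y=C,K_i,H_{i,m},F_i$ ($i\in I_0$).

A weight-preserving map between integrable $\mathcal U_q(\mathfrak{sl}_2)$-modules that commutes with $F$ also commutes with $E$. Indeed, a vector of weight $n\ge0$ killed by $F^{n+1}$ is killed by $E$. So the relation also holds for $y=E_i$ ($i\in I_0$), and these elements generate $\mathcal U_q$.

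Thus $Z'$ is a homomorphism from $V(\sigma\Lambda)$ to the twist of $V(\Lambda)$ by $\vartheta$. Both modules are simple, and $V(\sigma\Lambda)$ has only scalar endomorphisms. Hence exactly one $Z'$ is nonzero, and it is bijective.

Since $\mu=c\lambda_r$, the operator $Z$ changes $|\nu|^2-2cn$ by a constant. The extremal weights are those where this function is maximal. ∎

**Proposition 4.** *Put*
$$g(t)=\exp\Big(-\sum_{n>0}\frac{p^{sn}[sn]_p\,\beta_n}{n^2}\,t^{dn}\Big).$$
*For all $q\in(0,1)$,*
$$\kappa_\Lambda(z)=z^{(\lambda_r|\mu)+n_\Lambda-n_{\sigma\Lambda}}\,\frac{g(z^{-1})}{g(z)}.$$
*Consequently the average of $\mathsf e_\Lambda=-\kappa_\Lambda'(1)$ over any orbit of $\sigma$ is the number $\mathsf e$ of (0.1).*

*Proof:* Put $\Psi(z)=z^D\Psi z^{-D}$. Apply the adjoint of (5.1) to $x\otimes v\otimes v$. This gives
$$\Psi(z_1)\Psi(z_2)=\kappa_\Lambda(z_1/z_2)\,\Psi(z_2)\Psi(z_1).$$

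Take the matrix coefficient between $u=u_{\sigma^2\Lambda}$, of classical weight $\nu$, and $Z^2u$. Commuting $\Gamma_+$ past $\Gamma_-$ and using lemma 3, the left side gives
$$\|Z^2u\|^2\;z_1^{(\lambda_r|\nu+\mu)+n_\Lambda}\;z_2^{(\lambda_r|\nu)+n_{\sigma\Lambda}}\;g(z_2/z_1).$$
By remark §1.2,ii), the series $\log g$ converges beyond the unit circle. Comparing with the right side proves the formula for transcendental $q$. It extends to all $q$ by continuity.

In the average over an orbit the terms $n_\Lambda-n_{\sigma\Lambda}$ cancel, and one finds $-(\lambda_r|\mu)+2g'(1)/g(1)=\mathsf e$. ∎

## §7. The STATES and their ENERGY.

From now on $q\in(0,1)$, and derivatives in $z$ are taken along the unit circle.

**Notation 1.** On $\mathcal H_{\sigma^N\Lambda}\otimes W^{\otimes N}$ number the factors $W$ from $1$ to $N$. Let $P(z)=\Phi(z)\Phi^*$, acting on the first factor and on site $1$. Let $\hat R_j(z)=R(z)/\kappa_{\sigma^{N-1-j}\Lambda}(z)$, acting on sites $j,j+1$.

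Multiplying $\Phi^{(N)}(z_1,\dots,z_N)$ on the left by $P(z)$ replaces $z_1=1$ by $z$. Multiplying it by $\hat R_j(z)$ replaces $(z_j,z_{j+1})=(z,1)$ by $(1,z)$.

By proposition §4.5 the operator $A=\Phi D\Phi^*-D\otimes1$ is defined on $V(\sigma^N\Lambda)\otimes W$, and $P'(1)=-A$ there.

**Proposition 2.** *On $V(\sigma^N\Lambda)\otimes W^{\otimes N}$,*
$$\Phi^{(N)}D\,\Phi^{(N)*}=D+NA+\sum_{j=1}^{N-1}(N-j)\big(h_{j,j+1}-\mathsf e_{\sigma^{N-1-j}\Lambda}\big).\tag{7.1}$$

*Proof:* Start from $\Phi^{(N)}$. Create a parameter $z$ at site $1$ and move it to site $N$. Create another and move it to site $N-1$, and so on. This gives
$$\Phi^{(N)}(z,\dots,z)=G(z)\Phi^{(N)},$$
where $G(z)$ is a product in which $P(z)$ occurs $N$ times and $\hat R_j(z)$ occurs $N-j$ times. The left side is $z^D\Phi^{(N)}z^{-D}$. Hence
$$\Phi^{(N)}z^{-D}\Phi^{(N)*}=z^{-D}G(z).$$

Each factor on the right is unitary, tends strongly to $1$ as $z\to1$, and is differentiable at $1$ on $V(\sigma^N\Lambda)\otimes W^{\otimes N}$. So the product is differentiable there, and its derivative is the sum of the derivatives. Stone's theorem gives (7.1). ∎

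Together with theorem §5.3, this proves part A).

**Notation 3.** Let $\Omega_\Lambda$ act on the weight $\Lambda-\beta$ of $V(\Lambda)$ by a positive constant times $q^{(\rho|\beta)}$, with $\operatorname{tr}\Omega_\Lambda^2=1$. Write $\Phi=\sum_a\Phi_a\otimes w_a$ in an orthonormal weight basis of $W$, and put
$$\tilde\Phi_a=\Omega_\Lambda\Phi_a^*\Omega_{\sigma\Lambda}^{-1}.$$
By theorem §5.3,
$$\sum_a\Phi_a^*\Phi_a=1,\qquad\Phi_a\Phi_{a'}^*=\delta_{aa'}.\tag{7.2}$$

**Lemma 4.** *The $\tilde\Phi_a$ are bounded and satisfy (7.2). They map $V(\sigma\Lambda)$ to rapid vectors. In particular*
$$\sum_a\Phi_a\Omega_\Lambda^2\Phi_a^*=\Omega_{\sigma\Lambda}^2.\tag{7.3}$$

*Proof:* The $\Phi_a^*$ are the components of a vertex operator for $W^*$. Conjugation by $\Omega$ multiplies $e_i,f_i$ by $q_i^{-1},q_i$. So by remark §2.3 the $\tilde\Phi_a$ are the components of the vertex operator for $W^\vee$, up to a scalar.

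By §§4–5, applied to $W^\vee$, they have the stated properties up to that scalar. Thus (7.3) holds up to a positive constant. Taking traces shows that the constant is $1$. ∎

**Definition 5.** For $X$ acting on the sites $j-N+1,\dots,j$ put
$$\omega_\Lambda(X)=\operatorname{tr}\big(\Omega_{\sigma^{-j}\Lambda}^2\,\Phi^{(N)*}(1\otimes X)\Phi^{(N)}\big).$$
By (7.2) this does not change if a site is added on the left. By (7.3) it does not change if a site is added on the right. So $\omega_\Lambda$ is a state of the infinite chain, and translations permute these states along the orbits of $\sigma$.

**Theorem 6.** *Every translation invariant state $\omega$ satisfies $\omega(h)\ge\mathsf e$, and each $\omega_\Lambda$ has mean energy $\mathsf e$. Consequently the lowest eigenvalue of $\frac1N\sum_{j=1}^{N-1}h_{j,j+1}$ tends to $\mathsf e$.*

*Proof:* The restriction of $\omega$ to $N$ sites is a mixture of vector states $\psi$. Evaluate (7.1) on the vectors $u\otimes\psi$. The left side is nonnegative. On the right, $D$ contributes $0$, and $A$ contributes at most the norm of its compression to $u\otimes W$. By proposition §6.4,
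$$0\le\tfrac12N^2\big(\omega(h)-\mathsf e\big)+O(N).$$
This proves the inequality.

Next put $\chi_\Lambda(z)=\operatorname{tr}(\Omega_\Lambda^2\Phi^*\Phi(z))$. By (5.1) and (7.3),
$$\chi_\Lambda(z)-\chi_{\sigma\Lambda}(z)=\operatorname{tr}\Big(\Omega_\Lambda^2\,\Phi^{(2)*}\big(R(z)/\kappa_\Lambda(z)-1\big)\Phi^{(2)}(z,1)\Big).$$
Sum over an orbit of $\sigma$, so that the left side vanishes. Divide by $z-1$ and let $z\to1$. We get $\sum_\Lambda\big(\omega_\Lambda(h_{-1,0})-\mathsf e_\Lambda\big)=0$, which is the second claim.

The limit in the last claim is the minimum of $\omega(h)$ over the translation invariant states [6, §6.2]. ∎

This proves part B).

## §8. The SPECTRAL GAP.

**Definition 1.** Let $\mathcal K$ be the direct sum over $\Lambda\in P_\ell$ of the spaces of Hilbert–Schmidt operators on $\mathcal H_\Lambda$. Let $\mathcal K^{\rm alg}$ be the span of the operators $|x\rangle\langle y|$ with $x,y\in V(\Lambda)$. Put
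$$\mathsf T\xi=\sum_a\Phi_a^*\,\xi\,\tilde\Phi_a^*,\qquad\mathsf T(z)=\operatorname{Ad}(z^D)\circ\mathsf T\circ\operatorname{Ad}(z^{-D}).$$
For $Y$ bounded on $\mathcal H_{\sigma\Lambda}$ and $|z|=1$ we have
$$\mathsf T(z)(Y\Omega_{\sigma\Lambda})=\Phi(z)^*(Y\otimes1)\Phi(z)\,\Omega_\Lambda.\tag{8.1}$$

**Lemma 2.** i) *The $\mathsf T(z)$ with $|z|=1$ are commuting unitary operators.*

ii) *For $\xi\in\mathcal K^{\rm alg}$, the function $\mathsf T(z)\xi$ is holomorphic on the annulus $q^{1/2}<|z|<q^{-1/2}$.*

iii) *$\mathsf T(z)$ is a contraction for $q^{(\rho|\delta)}\le|z|\le1$.*

*Proof:* i) Unitarity follows from (7.2) for $\Phi_a$ and $\tilde\Phi_a$. Commutativity follows from (8.1) and (5.1), since $R$ is unitary and $|\kappa_\Lambda|=1$.

ii) We have $\mathsf T|x\rangle\langle y|=\sum_a|\Phi_a^*x\rangle\langle\tilde\Phi_ay|$, and all these vectors are rapid.

iii) The operator $\operatorname{Ad}\Omega$ differs from $\operatorname{Ad}q^{(\rho|\delta)D}$ by an operator that acts through the classical weight and commutes with $\mathsf T$. Therefore
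$$\mathsf T(q^{(\rho|\delta)})\xi=\sum_a\tilde\Phi_a\,\xi\,\Phi_a=(\mathsf T\xi^*)^*.$$
So $\mathsf T(z)$ is unitary on both boundary circles. Its matrix coefficients between vectors of $\mathcal K^{\rm alg}$ are Laurent polynomials in $z$, and the maximum principle applies. ∎

**Lemma 3.** *The module $V(\Lambda)$ is spanned by the vectors obtained by applying to $u_{\sigma^N\Lambda}$ a product of $N$ homogeneous components of the $\Phi_a^*$, for $N\ge0$.*

*Proof:* Let $V'$ be this span. It is stable under the $E_i$, by induction on $N$ and the identity
$$E_i\Phi^*(x\otimes w)=\Phi^*(E_ix\otimes w+K_ix\otimes E_iw).$$

The factorization $\Psi=\Gamma_-Z\Gamma_+$ specializes to our value of $q$. The operator $Z$ remains injective, because $\Psi$ is a nonzero multiple of an isometry. If $x$ is homogeneous and killed by the $H_{i,m}$ with $m>0$, then $Zx$ is the lowest component of $\Psi x$. So $V'$ contains all the vectors $Z^Nu$.

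By lemma §6.3, $V'$ thus contains infinitely many distinct extremal vectors $u_{w\Lambda}$, and so the Demazure modules $\mathcal U_q^+u_{w\Lambda}$. Demazure modules increase with the Bruhat order and exhaust $V(\Lambda)$. In an affine Weyl group, any given element lies below all but finitely many $w$, because the proper parabolic subgroups are finite. Hence $V'=V(\Lambda)$. ∎

**Lemma 4.** *The space $\mathcal K_0=\{\xi\mid\mathsf T(z)\xi=\mathsf T\xi\text{ for all }|z|=1\}$ is spanned by the $\Omega_\Lambda$.*

*Proof:* By (8.1) it contains the $\Omega_\Lambda$. It is stable under $\mathsf T^{\pm1}$, under $\operatorname{Ad}z^D$, and under the projections on the summands and on the classical weights. So we may take $\xi\in\mathcal K_0$ homogeneous and contained in one summand.

Then the $\xi_j=\mathsf T^j\xi$ ($j\in\mathbb Z$) are homogeneous, all of the same weight. Put $Y_j=\xi_j\Omega^{-1}$, a homogeneous operator on the corresponding module $V(\sigma^{-j}\Lambda)$. By (7.2),
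$$\xi_{j+1}\tilde\Phi_a=\Phi_a^*\xi_j,\qquad\Phi_a\xi_{j+1}=\xi_j\tilde\Phi_a^*.$$
This means
$$Y_{j+1}\Phi_a^*=\Phi_a^*Y_j,\qquad Y_{j+1}^*\Phi_a^*=\Phi_a^*Y_j^*,$$
and the same holds for each homogeneous component of $\Phi_a^*$.

Suppose that the weight of $Y_j$ is not zero. After exchanging $Y_j$ with $Y_j^*$ if necessary, we have $Y_ju=0$ for all $j$. Then $Y_0=0$ by lemma 3.

If the weight is zero, then $Y_ju=c_ju$. The scalar $c_j$ does not depend on $j$, since some $(u,\Phi_a^*u)$ is nonzero. Lemma 3, applied to $Y_j-c_0$, shows that $Y_0$ is a scalar. ∎

**Lemma 5.** *Let $\tau$ be holomorphic and nonconstant on $q^{1/2}<|z|<q^{-1/2}$, with $|\tau|=1$ for $|z|=1$ and $|\tau|\le1$ for $|z|<1$. Then $\tau'(1)/\tau(1)\ge\gamma$.*

*Proof:* The identity $\tau(z)\overline{\tau(1/\bar z)}=1$ shows that $\tau$ has no zeros. So
$$U(y,\theta)=-\log|\tau(e^{-y+i\theta})|$$
is harmonic and positive for $0<y<\eta/2$, and it vanishes at $y=0$. Its mean over $\theta$ is $wy$, where $w$ is the winding number of $\tau$. Thus $w$ is a positive integer.

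Expanding $U$ in a Fourier series gives, for $0<y<\eta/2$,
$$\frac{\tau'(1)}{\tau(1)}=\partial_yU(0,0)=\int_{-\pi}^{\pi}k_y(\theta)\,\frac{U(y,\theta)}{y}\,\frac{d\theta}{2\pi},\qquad k_y(\theta)=\sum_{n\in\mathbb Z}\frac{ny}{\sinh ny}e^{in\theta}.$$
By Poisson summation,
$$k_y(\theta)=\frac{\pi^2}{2y}\sum_{j\in\mathbb Z}\cosh^{-2}\frac{\pi(\theta+2\pi j)}{2y}\ \ge\ \frac{\pi^2}{2y}\cosh^{-2}\frac{\pi^2}{2y}.$$
Now use $w\ge1$ and let $y\to\eta/2$. ∎

**Theorem 6.** *For every $\Lambda\in P_\ell$ and every local observable $X$,*
$$\omega_\Lambda(X^*[\mathbf H,X])\ge\gamma\big(\omega_\Lambda(X^*X)-|\omega_\Lambda(X)|^2\big).$$

*Proof:* By lemma 2,i), the $\mathsf T(z)$ generate a commutative von Neumann algebra $L^\infty(\mathcal X)$. Each $\xi\in\mathcal K$ defines a measure $m_\xi$ on $\mathcal X$ of mass $\|\xi\|^2$. Let $\tau_n$ be the function corresponding to the $n$-th Fourier coefficient of $\mathsf T(z)$. By lemma 2,ii),
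$$\sum_n\theta^{-2|n|}\int|\tau_n|^2\,dm_\xi<\infty\qquad(\xi\in\mathcal K^{\rm alg},\ q^{1/2}<\theta<1).$$
Since $\mathcal K^{\rm alg}$ is dense, $\tau_x(z)=\sum\tau_n(x)z^n$ is holomorphic on $q^{1/2}<|z|<q^{-1/2}$ for almost every $x\in\mathcal X$. For each $z$, the operator $\mathsf T(z)$ is multiplication by $\tau_x(z)$.

Apply lemma 2,i) and iii) to a countable dense set of $z$. It follows that almost every $\tau_x$ is either constant or satisfies the hypotheses of lemma 5. Put $\epsilon(x)=\tau_x'(1)/\tau_x(1)$, and let $\Pi$ be the projection on $\mathcal K_0$. Then
$$\int\epsilon\,dm_\xi\ \ge\ \gamma\big(\|\xi\|^2-\|\Pi\xi\|^2\big).\tag{8.2}$$

After a translation, which only changes $\Lambda$, we may suppose that $X$ acts on the sites $2,\dots,N$ of a block $1,\dots,N$. We may also suppose that the state on this block is given by $\Omega_{\sigma\Lambda}$ in definition §7.5. Denote the state by $\omega$, and put
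$$\xi=\Phi^{(N)*}(1\otimes X)\Phi^{(N)}\,\Omega_{\sigma\Lambda}.$$
Then $\|\xi\|^2=\omega(X^*X)$, and $\|\Pi\xi\|^2=|\omega(X)|^2$ by lemma 4.

We have $\Phi^{(N+1)}(1,\dots,1,z)=\hat R_N(z)\cdots\hat R_1(z)P(z)\Phi^{(N+1)}$. So (8.1) gives
$$\mathsf T(z)\xi=\Phi^{(N+1)*}P(z)^*X(z)P(z)\,\Phi^{(N+1)}\Omega_\Lambda,\qquad X(z)=\hat R_1^*\cdots\hat R_N^*\,X\,\hat R_N\cdots\hat R_1.$$
For $z=e^{i\theta}$ we have $X(z)=X+i\theta[\mathbf H,X]+O(\theta^2)$ in norm. The unitary $P(z)$ commutes with $X$ and tends strongly to $1$. Hence $\mathsf T(e^{i\theta})\xi$ is differentiable in $\mathcal K$ at $\theta=0$, and the inner product of $\mathsf T\xi$ with the derivative is $i\,\omega(X^*[\mathbf H,X])$.

In the spectral representation the derivative is $i\epsilon\,\mathsf T\xi$, because this is the pointwise limit of the difference quotients. Therefore
$$\omega(X^*[\mathbf H,X])=\int\epsilon\,dm_\xi,$$
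and (8.2) concludes the proof. ∎

The inequality says that $\omega_\Lambda$ is a ground state. It also says that the Hamiltonian of its GNS representation has a one-dimensional kernel and no spectrum in $(0,\gamma)$. Such a state is pure [6, §5.3.3]. This proves part C).

## §9. EXAMPLES and the ISOTROPIC CHAINS.

**Remark 1.** Formula (0.1) gives the following values. They refer to the vector module of $A_{M-1}^{(1)}$, the module of spin $s/2$ of $A_1^{(1)}$, and the three-dimensional module of $A_2^{(2)}$ (the Izergin–Korepin chain):
$$\mathsf e=-\frac{M-1}{M}-2\sum_{n\ge1}\frac{q^n[(M-1)n]_q}{[Mn]_q},\qquad\mathsf e=-\frac s2-2\sum_{n\ge1}\frac{q^{sn}[sn]_q}{[2n]_q},$$
$$\mathsf e=-1-2\sum_{n\ge1}\frac{q^{2n}}{q^{2n}+(-1)^{n-1}+q^{-2n}}.$$

Let $\psi$ denote the digamma function.

**Corollary 2.** i) *The Sutherland chain $\sum_j\mathrm{Flip}_{j,j+1}$ with sites $\mathbb C^M$ has ground state energy per site*
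$$1-\frac2M\big(\psi(1)-\psi(1/M)\big).$$

ii) *For two sites of spin $s/2$, let $P_J$ be the projection on total spin $J$. The Takhtajan–Babujian chain, with local term $-\sum_{J=0}^{s-1}\big(\sum_{i=J+1}^s\frac1i\big)P_J$, has ground state energy per site*
$$-\frac12\Big(\psi\Big(\frac{s+1}2\Big)-\psi\Big(\frac12\Big)\Big).$$
*For spin $1$, this says that $\sum_j\big(\mathbf S_j\cdot\mathbf S_{j+1}-(\mathbf S_j\cdot\mathbf S_{j+1})^2\big)$ has energy $-4$ per site.*

*Proof:* The spectral decompositions of $R$ are known [25]. In case i), $R(z)$ is $1$ on the $q$-symmetric tensors and $\frac{z-q^2}{1-q^2z}$ on the $q$-antisymmetric ones. In case ii), it acts on the component of spin $J$ by $\prod_{i=J+1}^s\frac{z-q^{2i}}{1-q^{2i}z}$.

As $\eta\to0$, the operator $\eta h$ therefore tends to $\frac12(\mathrm{Flip}-1)$ in case i), and to the stated local term in case ii). The ground state energy per site is $1$-Lipschitz in the local term, so it suffices to find the limit of $\eta\mathsf e$. The sums of remark 1 are Riemann sums, and the two limits are
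$$-2\int_0^\infty e^{-x}\frac{\sinh(M-1)x}{\sinh Mx}\,dx=-\frac1M\big(\psi(1)-\psi(1/M)\big),$$
$$-2\int_0^\infty e^{-sx}\frac{\sinh sx}{\sinh2x}\,dx=-\frac12\Big(\psi\Big(\frac{s+1}2\Big)-\psi\Big(\frac12\Big)\Big).\qquad∎$$

## §10. APPENDIX: NOTATIONS.

| Symbol | Meaning | Place |
|---|---|---|
| $\tilde d_i,\ \lambda_i,\ b_m,\ t_i$ | data of the Drinfeld realization | §1.1, §1.2 |
| $c,\ D,\ \pi_n,\ \hat V(\Lambda)$ | level, degree, projections, completion | §2.1 |
| $W,\ v,\ \mu,\ d,\ p,\ s,\ \mathsf a$ | the module and its data | §2.2 |
| $\sigma$ | permutation of $P_\ell$ | §2, (P) |
| $\mathcal A,\ \mathcal H_\Lambda$ | functions regular on $(0,1)$; Hilbert space | §2.4 |
| $\mathcal G,\ \mathcal G_+$ | groups of infinite products | §2.5 |
| $R,\ h$ | R-matrix and local Hamiltonian | §2.7 |
| $\Phi,\ \Phi^{(N)},\ \kappa_\Lambda$ | vertex operator, iterates, exchange scalar | §3.4, §5.2, §5.3 |
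| $\Psi,\ \Gamma_\pm,\ Z$ | extremal component and its factors | §6.1 |
| $\Omega_\Lambda,\ \tilde\Phi_a,\ \omega_\Lambda$ | vacuum, dual operators, states | §7.3, §7.5 |
| $\mathcal K,\ \mathsf T(z)$ | Hilbert–Schmidt space, transfer operator | §8.1 |
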